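\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[round]{natbib}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\DeclareMathOperator{\sgn}{sgn}
\def\R{\mathbb R}
\def\cB{\mathcal B}
\def\eps{\varepsilon}
\def\tO{\widetilde O}
\def\la{\langle}
\def\ra{\rangle}

\title{Failure of Propagation of Chaos for Self-Gravitating Sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In one-dimensional gravity, the acceleration of a particle is determined by its rank. If the particles start independently from a common law, their empirical measure is known to converge to a solution of the Vlasov--Poisson equation, provided that this solution has bounded spatial density. It is shown that without this proviso the law of large numbers can fail at arbitrarily small times: the empirical measure stays random as the number of particles tends to infinity, along every subsequence. For each $p<2$, this happens for a dense set of initial densities in $L^p$. For each $q<\infty$, it also happens for cold data with density in $L^q$ and velocity in $W^{1,q}$. As a consequence, energy-conserving Lagrangian solutions of the gravitational Vlasov--Poisson equation on the line are not unique. The construction nests unstable three-body systems, which pass one bit of sampling noise from the smallest occupied scale up to a fixed scale.
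\end{abstract}

\section{Introduction}\label{sec:intro}

Large systems of weakly interacting particles are commonly described by a deterministic density. In stellar dynamics, for example, one expects that two independent samples of many stars from the same distribution evolve in the same way on large scales. This principle is called propagation of chaos \citep{szn}, and it underlies the interpretation of $N$-body simulations. Its simplest gravitational test case is a system of parallel sheets of matter that pass freely through each other \citep{hf,ryb}.

For Lipschitz forces, chaos propagates for every initial law \citep{bh,dob}. For singular forces, the known results require some regularity of the limiting solution \citep[see, e.g.,][]{hj,lp,ser}. The force between two sheets is a borderline case, since it is bounded and has a single jump. The mean-field limit in dimension one was first justified by \citet{tro}. \citet{hau} derived it, for both signs of the force, from a stability estimate around any solution with bounded spatial density. For the one-dimensional plasma equation, \citet{zm} constructed weak solutions from measure data, and \citet{mmz} found measure solutions that lose uniqueness when charge concentrates at a point. The latter mechanism relies on repulsion, which allows a point charge to break up.

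These results leave open whether self-gravitating sheets propagate chaos for every initial density, and whether weak solutions of their limit equation are unique. In this paper, we answer both questions in the negative. The sheets are sampled independently from one fixed, compactly supported density, and they follow the exact equations of motion, with no noise, cut-off or external force.

The idea that uncertainty can travel from arbitrarily small scales to large ones in finite time goes back to \citet{lor}. Instability of self-similar solutions gives non-uniqueness for forced fluid equations \citep{vis,abc}. Cascades built from simple gates appear in the averaged Navier--Stokes equation of \citet{tao} and in the multi-scale lattice models of \citet{mr}. Our construction follows this line of thought, with the constraint that each gate must itself be made of sheets.

To fix the question, let $z_i(0)=(x_i(0),\dot x_i(0))$, $i=1,\dots,N$, be independent with law $\mu_0$ on $\R^2$, and let
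\begin{equation}\label{eq:N}
\ddot x_i=-\frac1N\sum_{j=1}^N\sgn(x_i-x_j)=1-2R_i(t),\qquad \mu^N_t=\frac1N\sum_{i=1}^N\delta_{z_i(t)} .
\end{equation}
Here $\sgn 0=0$, and $R_i(t)$ is the fraction of sheets to the left of $x_i(t)$, with ties counted as one half. The expected limit of $\mu^N_t$ solves the Vlasov--Poisson equation
\begin{equation}\label{eq:VP}
\partial_tf+v\,\partial_xf+\partial_v\big[(1-2F_t(x))f\big]=0,\qquad F_t(x)=\int_{-\infty}^x\int_\R f(t,y,v)\,dv\,dy .
\end{equation}
Chaos propagates if $\mu^N_t$ converges weakly, in probability, to a deterministic measure.

Section~\ref{sec:model} describes the features of the dynamics that we use, and Section~\ref{sec:sum} introduces the quantities that are tracked from one scale to the next. The initial laws are defined in Section~\ref{sec:con}. The results are stated in Section~\ref{sec:theory} and discussed in Section~\ref{sec:disc}, with all proofs in the appendices.

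\section{A Rank-Driven Model for Sheets}\label{sec:model}

By a \emph{system} we mean finitely many sheets with masses $m_i>0$ and Lipschitz velocities such that, for almost every $t$,
\begin{equation}\label{eq:sys}
\ddot x_i=-\sum_jm_j\sgn(x_i-x_j).
\end{equation}
Solutions exist for all initial states. To see this, smooth the sign function and pass to the limit. Sheets that coincide on a set of times have equal accelerations almost everywhere on that set, so their mutual forces, being antisymmetric, drop out. Our results hold for any measurable choice of solutions.

For a sheet in a group $G$, the acceleration has an outer and an inner component,
\begin{equation}\label{eq:split}
\ddot x_i=-\sum_{j\notin G}m_j\sgn(x_i-x_j)-\sum_{j\in G}m_j\sgn(x_i-x_j).
\end{equation}
We call $G$ \emph{isolated} on a time interval if every other sheet stays strictly to the left of all of $G$ or strictly to the right of all of $G$. The outer component is then one constant, common to all members. Hence an isolated group, viewed in a uniformly accelerated frame, is itself a system, however heavy its neighbors are.

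Equation \eqref{eq:sys} is invariant under translations in position and velocity. For $\lambda,\tau>0$, it is also invariant when
\begin{equation}\label{eq:scale}
\text{mass, time, position, velocity are multiplied by}\quad \lambda,\ \ \tau,\ \ \lambda\tau^2,\ \ \lambda\tau .
\end{equation}

Three sheets already have unstable motions \citep{lm}. For unit masses at $X_-,X_0,X_+$, put $r=(X_+-X_-)/2$ and $y=X_0-(X_++X_-)/2$. Then
\begin{equation}\label{eq:three}
(\ddot r,\ddot y)=\begin{cases}(-2\sgn r,\ 0),& |r|>|y|,\\ (-\sgn r,\ -3\sgn y),&|r|<|y|.\end{cases}
\end{equation}
If $(r,\dot r,y,\dot y)=(1,0,0,0)$ at time $0$, the outer sheets exchange places every two time units while the middle sheet rests. We will see that each exchange multiplies a small displacement of the middle sheet, in the unstable direction, by $-\Lambda$, where
\[\Lambda=2+\sqrt3 .\]

\section{Summary Measures for Groups of Sheets}\label{sec:sum}

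Let $G$ be a group with mass $M_G$ and center of mass $\bar x_G$, and write $\xi_i=x_i-\bar x_G$. We refer to $(\bar x_G,\dot{\bar x}_G)$ as its \emph{center}.

\paragraph{Internal energy} The spread of the group is measured by
\[
e_G=\frac12\sum_{i\in G}m_i\dot\xi_i^2+\frac12\sum_{i,j\in G}m_im_j|x_i-x_j| .
\]
It is constant while $G$ is isolated, and
\begin{equation}\label{eq:e}
\sum_{i\in G}m_i\dot\xi_i^2\le2e_G,\qquad \sum_{i\in G}m_i|\xi_i|\le 2e_G/M_G .
\end{equation}

\paragraph{Virial} The center of an isolated group carries no information about its internal motion. The quantity that a fast passing sheet does detect is
\begin{equation}\label{eq:J}
J_G=\sum_{i\in G}m_i\xi_i\dot\xi_i=\frac1{2M_G}\sum_{i,j\in G}m_im_j(x_i-x_j)(\dot x_i-\dot x_j).
\end{equation}
Under \eqref{eq:scale} it is multiplied by $(\lambda\tau)^3$.

\paragraph{Signal} For a large integer $T$, fixed below, the signal of a system with virial $J$ is
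\begin{equation}\label{eq:chi}
\chi=8\sqrt3\,T^2J(2T).
\end{equation}
Values near $0$ and near $1$ will encode the two states of a bit.

\section{Construction}\label{sec:con}

The basic unit consists of three heavy groups near the periodic motion of Section~\ref{sec:model} and one light group. The light group starts just to the left of the rightmost heavy group, crosses it at high speed $U$ at a time close to $t_*$, and flies off. The parameters are
\begin{equation}\label{eq:par}
\begin{gathered}
\delta=\Lambda^{-T}/T,\qquad \tau=e^{-\sqrt T},\qquad U=T^2,\qquad \Delta=\tau^{3/2},\qquad t_*=2T\tau+\Delta,\\
(\lambda\tau)^3=8\sqrt3\,T^2U^2\delta,\qquad m=3\lambda/(1-\lambda).
\end{gathered}
\end{equation}
Thus $m=\lambda(3+m)$. As $T\to\infty$, $\tau$ is smaller than any power of $1/T$, and $\lambda=\Lambda^{-T/3}e^{O(\sqrt T)}$ is smaller than any power of $\tau$.

Let $D^0(t)=U(t-t_*)+\frac12(1+m)(t-t_*)^2$, and consider the points
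\begin{equation}\label{eq:pts}
\hat z_-=(-1,0),\quad \hat z_0=(0,-\delta),\quad \hat z_+=(1-mt_*^2,\,2mt_*),\quad \hat z_*=\hat z_++\big(D^0(0),\dot D^0(0)\big).
\end{equation}
Translate them by a common vector to obtain $z_-,z_0,z_+,z_*$ with
\begin{equation}\label{eq:center}
z_-+z_0+z_++mz_*=0 .
\end{equation}
Define
\[\Sigma(x,v)=z_*+(\lambda\tau^2x,\lambda\tau v),\qquad \cB=[-2,2]\times[-2U,2U].\]
For large $T$, the contraction $\Sigma$ maps $\cB$ into itself. Denote its fixed point by $z_\infty=(x_\infty,v_\infty)$.

We consider systems that are partitioned into groups $G_-,G_0,G_+,G_*$ and satisfy, for some $\eps>0$:
\begin{enumerate}[label=(A\arabic*)]
\item\label{a1} The masses of the four groups are within $\eps$ of $1,1,1,m$, respectively.
\item\label{a2} For $a\in\{-,0,+\}$, the sheets of $G_a$ start within $\eps$ of $z_a$, except for some sheets of $G_0$, of total mass at most $\eps$, which start within $\eps$ of the origin.
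\item\label{a3} The sheets of $G_*$ start in $\Sigma\cB$, and their center starts within $\eps$ of $z_*$.
\end{enumerate}
Nothing else is assumed about $G_*$, so it can be a scaled copy of the whole arrangement.

For small $\eta>0$, let $B_-,B_0,B_+,B_\circ$ be the closed discs of radius $\eta$ around $z_-,z_0,z_+$ and the origin. The position of $z_0$ is $-(1+o(1))m/3$, and that of $z_*$ lies $(1+o(1))Ut_*$ to the left of that of $z_+$. So for large $T$ and small $\eta$, the four discs and $\Sigma\cB$ lie in $\cB$ and have disjoint projections on the $x$-axis. Let $\gamma$ be a measure carried by the discs, with masses
\[\pi_-=\pi_+=1,\qquad \pi_0=1-\eta,\qquad \pi_\circ=\eta .\]
Let $\nu$ be a probability measure whose support is compact and avoids the line $x=x_\infty$. For large $n_0$, our initial law is
\begin{equation}\label{eq:mu0}
\mu_0=\big(1-(3+m)\lambda^{n_0}\big)\,\nu+\sum_{n\ge n_0}\lambda^n\,(\Sigma^n)_\#\gamma .
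\end{equation}
The four sets $\Sigma^nB_a$ form \emph{level} $n$. We use two choices of $\gamma$ and $\nu$.

\paragraph{Densities} If $\gamma$ and $\nu$ have smooth densities, then $\mu_0$ has a compactly supported density $f_0$ that is smooth outside $z_\infty$.

\paragraph{Cold data} Let $\gamma$ have a bounded density on the horizontal diameter of each disc, and let $\nu$ be uniform on $[3,4]\times\{0\}$. Outside the projection of $\Sigma\cB$, choose a Lipschitz function $v_0$ that vanishes for $|x|\ge2$ and whose graph contains the four diameters and ends at the points $\Sigma(\pm2,0)$. Extend it continuously by requiring that $\Sigma$ map its graph over $[-2,2]$ into itself. Then $\mu_0=\rho_0(x)\,dx\otimes\delta_{v_0(x)}$ for a probability density $\rho_0$.

\section{Theoretical Results}\label{sec:theory}

We first describe how the signal of the light group determines the signal of the whole system. In its own units, the former is
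\[\chi_*=8\sqrt3\,T^2(\lambda\tau)^{-3}J_{G_*}(2T\tau).\]

\begin{prop}\label{prop:gate}
For every sufficiently large $T$ there is $\eps>0$ such that every system satisfying \ref{a1}--\ref{a3} has the following properties.
\begin{enumerate}[(i)]
\item The group $G_*$ is isolated on $[0,2T\tau]$. At time $2T\tau$ its spatial diameter is at most $\Delta/10$, there are other sheets on both sides of it, and all of these are at distance at least $\Delta$ from it.
\item If $|\chi_*|\le2$, then $\big|\chi-(1-\chi_*)^2\big|\le1/100$.
\end{enumerate}
\end{prop}

The map $\chi\mapsto(1-\chi)^2$ has the attracting cycle $0\mapsto1\mapsto0$. Each level therefore negates the bit that it receives, and errors do not accumulate.

We say that $\mu_0$ \emph{loses chaos instantly} if there are $c>0$, times $t_n\downarrow0$ and functions $\psi_n\in C_c(\R^4)$ such that, for each $n$, the statistic $\Phi_n^N=\iint\psi_n\,d\mu^N_{t_n}\,d\mu^N_{t_n}$ of the system \eqref{eq:N} satisfies
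\begin{equation}\label{eq:main}
\liminf_{N\to\infty}P\big(\Phi^N_n\le\tfrac14\big)\ge c\qquad\text{and}\qquad \liminf_{N\to\infty}P\big(\Phi^N_n\ge\tfrac12\big)\ge c .
\end{equation}
In that case no subsequence of $(\mu^N_{t_n})_N$ converges in probability to a deterministic measure. The main result is the following.

\begin{thm}\label{thm:main}
\begin{enumerate}[(a)]
\item Let $1\le p<2$. Every probability density in $L^p(\R^2)$ is a limit, in $L^1\cap L^p$, of probability densities $f_0$ that are compactly supported, are smooth outside one point, and lose chaos instantly.
\item Let $1\le q<\infty$. There are compactly supported $\rho_0\in L^q(\R)$ and $v_0\in W^{1,q}(\R)$ such that the law $\rho_0(x)\,dx\otimes\delta_{v_0(x)}$ loses chaos instantly.
\end{enumerate}
\end{thm}

In case (a), both outcomes in \eqref{eq:main} lead to solutions of the limit equation.

\begin{cor}\label{cor:nonuniq}
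For each density $f_0$ constructed in Theorem~\ref{thm:main}(a), equation \eqref{eq:VP} has two global, weakly continuous distributional solutions with initial value $f_0$ that differ at every time $t_n$. Each is transported by an area-preserving flow of its own vector field, is equimeasurable with $f_0$ at all times, and conserves energy.
\end{cor}

\section{Discussion}\label{sec:disc}

The randomness in Theorem~\ref{thm:main} comes from very few sheets. A sample of size $N$ resolves about $\log N/\log(1/\lambda)$ levels. On the events used in the proof, a bounded number of sheets, of total mass $O(1/N)$, decide at which level the chain of negations starts. The parity of that level is then visible at a scale that does not depend on $N$.

The ranges of exponents are dictated by scaling. The transformation \eqref{eq:scale} multiplies $\int f^p$ by $\lambda^{2-p}\tau^{3-3p}$, so ever lighter and faster copies of one profile can only be summed when $p<2$. For cold data with $\rho_0$ bounded and $v_0$ Lipschitz, the map $x\mapsto x+tv_0(x)+t^2(1-2F_0(x))/2$ has slope at least $1/2$ for a short time. The spatial density then stays bounded, which is the situation treated by \citet{hau}. Theorem~\ref{thm:main}(b) covers every $q$ below this endpoint.

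The constant $c$ that we obtain is very small, and we do not identify the limiting laws of $\mu^N_t$. The discrete self-similarity of \eqref{eq:mu0} suggests that they depend periodically on $\log N$. Proving this would require an analysis of the levels that contain only a few sheets.

\section*{Appendices}
\appendix

\section{Amplification by Three Sheets}

We describe three unit masses by $\mathbf h=(\alpha,\beta,y,w)$, where $(r,\dot r,y,\dot y)=(1+\alpha,\beta,y,w)$, and put
\[u=\sqrt3\,y+w,\qquad \tilde u=\sqrt3\,y-w,\qquad \|\mathbf h\|=\max(|\alpha|,|\beta|,|u|,|\tilde u|).\]
For small $\mathbf h$, the internal energy is $4+\mathcal E$, and
\[\mathcal E=4\alpha+\beta^2+w^2/3,\qquad J=2(1+\alpha)\beta+\tfrac23yw .\]
A solution is \emph{transversal} if no two sheets ever have both the same position and the same velocity.

\begin{lem}\label{lem:step}
For small $\mathbf h$, there is a transversal solution of \eqref{eq:three} on $[0,2]$ that starts from $\mathbf h$. Let $\mathbf h'$ be its state at time $2$, after the labels $+$ and $-$ are exchanged. With $a=|\alpha|+|\beta|$ and $\kappa=|y|+|w|$, we have $\mathcal E'=\mathcal E$ and
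\begin{align*}
(u',\tilde u')&=(-\Lambda u,-\Lambda^{-1}\tilde u)+O(\kappa^2+a\kappa),\\
\beta'&=\beta+2\alpha-y(y+w)/2+O(a^2+\kappa^3),\\
J'&=J+\mathcal E+(\Lambda u^2+\Lambda^{-1}\tilde u^2)/4+O(a^2+\kappa^3).
\end{align*}
\end{lem}

\begin{proof}
The parabola $1+\alpha+\beta t-t^2$ vanishes at $\theta=1+(\alpha+\beta)/2+O(a^2)$, with slope $-V$, where $V=2+O(a)$. Put $b=y+w\theta$. By the symmetry $(y,w)\mapsto(-y,-w)$, we may assume $b\ge0$. The solution is
\begin{align*}
r(t)&=1+\alpha+\beta t-t^2+\tfrac12(t-\theta_1)_+^2+(t-\theta_2)_+^2+\tfrac12(t-\theta_3)_+^2,\\
y(t)&=y+wt-\tfrac32(t-\theta_1)_+^2+\tfrac32(t-\theta_3)_+^2,
\end{align*}
where $\theta_1\le\theta_2\le\theta_3$ are the times at which $r(t)$ equals $y(t)$, $0$ and $-y(t)$. At these times $\dot r$ is close to $-2$ and $\dot y$ is small, so the solution is transversal. Solving the three equations in turn gives, up to $O(\kappa^3+a\kappa^2)$,
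\[
\theta_1-\theta=-\frac bV-\frac{b^2}8+\frac{wb}4,\qquad \theta_2-\theta=\frac{b^2}{16},\qquad \theta_3-\theta=\frac bV-\frac{b^2}2+\frac{wb}4 .
\]
Since $\beta'=-\dot r(2)=-\beta-4+\theta_1+2\theta_2+\theta_3$, the formula for $\beta'$ follows. Next, $\theta_3-\theta_1=y+w+O(\kappa^2+a\kappa)$, so that
\[(y',w')=(-2y-w,\,-3y-2w)+O(\kappa^2+a\kappa),\]
which is the first formula. Conservation of energy gives $\mathcal E'=\mathcal E$ and hence $\alpha'=O(a+\kappa^2)$. Finally, up to $O(a^2+\kappa^3)$,
\[J'-J=2(\beta'-\beta)+\tfrac23(y'w'-yw)=\mathcal E+3y^2+3yw+w^2,\]
and $3y^2+3yw+w^2=(\Lambda u^2+\Lambda^{-1}\tilde u^2)/4$.
\end{proof}

\begin{lem}\label{lem:amp}
For large $T$ and $\|\mathbf h\|\le4\delta$, there is a transversal solution on $[0,2T]$ that starts from $\mathbf h$, and its signal is $(u/\delta)^2+O(1/T)$.
\end{lem}

\begin{proof}
Let $\mathbf h_k$ be the iterates of the map in Lemma~\ref{lem:step}, and put $\sigma_k=\delta\Lambda^k$, so that $\sigma_k\le1/T$ for $k\le T$. The linear part of the map sends $(\alpha,\beta)$ to $(\alpha,2\alpha+\beta)$. As $3<\Lambda$, we get $\|\mathbf h_{k+1}\|\le\Lambda\|\mathbf h_k\|(1+C\|\mathbf h_k\|)$. Since $\sum_{k\le T}\sigma_k=O(1/T)$, induction gives $\|\mathbf h_k\|\le8\sigma_k$ for $k\le T$. Summing the quadratic errors, we obtain
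\[u_k=(-\Lambda)^ku+O(\sigma_k^2),\qquad \tilde u_k=O(\delta+\sigma_k^2).\]
Because $\mathcal E=O(\delta)$ is conserved, $\alpha_k=O(\delta+\sigma_k^2)$, and then $\beta_k=O(T\delta+\sigma_k^2)$. Therefore
\[J_{k+1}-J_k=\tfrac14\Lambda^{2k+1}u^2+O(\delta+\sigma_k^3).\]
We sum over $k<T$, using $J_0=O(\delta)$ and $\Lambda/(\Lambda^2-1)=1/(2\sqrt3)$. This yields $J_T=\Lambda^{2T}u^2/(8\sqrt3)+O(T^{-3})$, and the claim follows from \eqref{eq:chi}.
\end{proof}

The next lemma shows that thin groups move like single sheets. It is a modulated energy argument in the sense of \citet{bre}. We write $\|\xi\|^2=\sum_im_i\xi_i^2$.

\begin{lem}\label{lem:thin}
Let $(X_a)$ be a transversal solution for three unit masses on $[s_0,s_1]$. Consider a sequence of systems, each partitioned into three groups whose masses tend to $1$, and put $\xi_i=x_i-X_a$ for $i$ in group $a$. If $\|\xi\|+\|\dot\xi\|\to0$ at time $s_0$, then the same holds uniformly on $[s_0,s_1]$.
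\end{lem}

\begin{proof}
Let $e=\frac12\|\dot\xi\|^2+\frac12\sum m_im_j|\xi_i-\xi_j|$, where the sum is over pairs in the same group. Then $e(s_0)\to0$ and $\dot e=\sum_im_i\dot\xi_iA_i$, where $A_i$ is the outer component in \eqref{eq:split} minus $\ddot X_a$. Put
\[d(t)=\min_{a\ne b}|X_a(t)-X_b(t)|,\qquad \ell(t)=\|\xi(s_0)\|+\int_{s_0}^t\sqrt{2e}\ \ge\ \|\xi(t)\| .\]
Sheets $i$ and $j$ of different groups are ordered like the corresponding $X_a$ unless $|\xi_i|+|\xi_j|\ge d$. Hence $\|A\|\le o(1)+C\min(1,\ell/d)$, and
\begin{equation}\label{eq:ell}
\dot\ell(t)=\sqrt{2e(t)}\le o(1)+C\int_{s_0}^t\min(1,\ell/d).
\end{equation}
The functions $\ell$ are uniformly Lipschitz, and $d$ has finitely many zeros. So any subsequential limit, again denoted by $\ell$, is nondecreasing and satisfies
\[\ell(t)\le C\int_{s_0}^t(t-s)\min\{1,\ell(s)/d(s)\}\,ds .\]
Suppose that its last zero $t'$ is less than $s_1$. By transversality, $d(s)\ge c(s-t')$ on an interval $[t',t'+h]$. The supremum $K$ of $\ell(t)/(t-t')^2$ over $(t',t'+h]$ is finite, and the last display gives $K\le ChK/c$. For small $h$ this forces $K=0$, a contradiction. Thus $\ell\to0$ uniformly, and $e\to0$ uniformly by \eqref{eq:ell}.
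\end{proof}

\section{Details on the Main Results}

\begin{proof}[Proof of Proposition~\ref{prop:gate}]
We write $\tO(a)$ for a quantity bounded by $CT^Ca$ with an absolute constant $C$, and $o(\cdot)$ refers to $T\to\infty$. We take $\eps\le\lambda^4$, so that terms $\tO(\eps)$ are smaller than all other errors below. We undo the translation in \eqref{eq:center} and work with the points \eqref{eq:pts}. Let $M_a$ and $\bar x_a$ be the mass and center of mass of $G_a$, and put $t^\pm=t_*\pm\Delta$, so that $t^-=2T\tau$. All accelerations are bounded by the total mass, which is at most $4$.

\emph{Step 1: the order of the groups.} Since $t^+=\tO(\tau)$, the groups $G_-$ and $G_0$ are isolated on $[0,t^+]$ and lie to the left of $G_*\cup G_+$. For $i\in G_*$, $j\in G_+$ and $t\le t^+$, assumptions \ref{a2} and \ref{a3} give
\begin{equation}\label{eq:pair}
x_i-x_j=U(t-t_*)+\tO(\tau^2),\qquad \dot x_i-\dot x_j=U+\tO(\tau).
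\end{equation}
Thus $x_i-x_j\le-\Delta$ on $[0,t^-]$, and the pair crosses exactly once in $[0,t^+]$, at a time $s_{ij}\in(t^-,t^+)$. In particular $G_*$ is isolated on $[0,t^-]$. Its inner accelerations are $O(\lambda)$, so $\xi_i=x_i-\bar x_*$ satisfies
\begin{equation}\label{eq:size}
\xi_i=\tO(\lambda\tau^2),\qquad \dot\xi_i=\tO(\lambda\tau)\qquad\text{on }[0,t^-].
\end{equation}
This proves (i). Up to time $2T$, the velocities in $G_*$ exceed $U-1-8T$, while all others are below $1+8T$. Hence $G_*$ lies to the right of all other sheets on $[t^+,2T]$.

\emph{Step 2: the group $G_+$ stays thin.} Let $s_i$ be the time at which $x_i=\bar x_+$, and let $\bar s$ be the time at which $D=\bar x_*-\bar x_+$ vanishes. By averaging \eqref{eq:pair}, these times are well defined and lie in $(t^-,t^+)$. Put $\zeta_j=x_j-\bar x_+$. All the relative velocities in \eqref{eq:pair} exceed $1$, so
\begin{equation}\label{eq:times}
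|s_{ij}-s_i|\le|\zeta_j(s_i)|,\qquad |s_i-\bar s|\le|\xi_i(\bar s)|.
\end{equation}
The outer acceleration of $j\in G_+$ is $2\sum_{i\in G_*}m_i(\mathbf 1_{\{t>s_{ij}\}}-\mathbf 1_{\{t>s_i\}})$ plus a term independent of $j$, which does not affect $e_{G_+}$. Also $|\dot\zeta_j|\le1$. By \eqref{eq:times} and \eqref{eq:e}, the total variation of $e_{G_+}$ on $[0,t^+]$ is therefore at most
\[2\sum_{i,j}m_im_j|s_{ij}-s_i|\le C\lambda\sup_{[0,t^+]}e_{G_+}.\]
It follows that $e_{G_+}\le2e_{G_+}(0)=O(\eps)$ on $[0,t^+]$. Denote mass-weighted averages over $i\in G_*$ and $j\in G_+$ by $\la\cdot\ra$, and over $j$ alone by $\la\cdot\ra_j$. We conclude that
\begin{equation}\label{eq:sij}
\la|s_{ij}-s_i|\ra_j=O(\eps)\qquad\text{for every }i\in G_* .
\end{equation}

\emph{Step 3: the group $G_*$ hardly changes during the crossing.} Let $\omega=\max_i|s_i-\bar s|$. We have
\[\ddot\xi_i=O(\lambda)-2M_+\big(\la\mathbf 1_{\{t>s_{ij}\}}\ra_j-\la\mathbf 1_{\{t>s_{ij}\}}\ra\big).\]
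By \eqref{eq:sij}, the last term has $L^1$ norm $O(\omega+\eps)$ on $[t^-,t^+]$. So \eqref{eq:size} and \eqref{eq:times} give $\omega\le\tO(\lambda\tau^2)+C\Delta(\omega+\eps)$, whence $\omega=\tO(\lambda\tau^2)$. Between $t^-$ and $\bar s$, the velocity $\dot\xi_i$ thus changes by $\tO(\lambda\Delta)$, and $\xi_i$ changes by $\tO(\lambda\tau\Delta)$. Therefore
\begin{equation}\label{eq:vir}
\la\xi_i\dot\xi_i\ra(\bar s)=J_{G_*}(t^-)/M_*+\tO(\lambda^2\tau^{7/2}),\qquad \la(s_{ij}-\bar s)^2\ra=\tO(\lambda^2\tau^4).
\end{equation}

\emph{Step 4: the mean crossing time reveals the virial.} Taylor expansion of $x_i-\bar x_+=D+\xi_i$ at $\bar s$ gives $0=\xi_i+(\dot D+\dot\xi_i)(s_i-\bar s)+O(\omega^2)$, with $\xi_i$, $\dot\xi_i$ and $\dot D=U+\tO(\tau)$ evaluated at $\bar s$. Hence
\begin{equation}\label{eq:taylor}
s_i-\bar s=-\frac{\xi_i}{\dot D}+\frac{\xi_i\dot\xi_i}{\dot D^2}+\tO(\lambda^2\tau^4).
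\end{equation}
The first term on the right has average exactly zero. To locate $\bar s$, note that $\ddot D=(M_++M_*)(1-2\la\mathbf 1_{\{t>s_{ij}\}}\ra)$. By \eqref{eq:pts} and \ref{a1}--\ref{a3},
\[0=D(\bar s)=D^0(\bar s)-(M_++M_*)\la(\bar s-s_{ij})_+^2\ra+\tO(\eps),\]
so that $\bar s-t_*=\tO(\lambda^2\tau^4)$ by \eqref{eq:vir}. By \eqref{eq:par}, we have $J_{G_*}(t^-)/U^2=\delta\chi_*$ and $\tO(\lambda^3\tau^{7/2})=o(\delta)$. Averaging \eqref{eq:taylor} now yields
\begin{equation}\label{eq:read}
M_*\la s_{ij}-t_*\ra=\delta\chi_*+o(\delta),\qquad M_*\la(s_{ij}-t_*)^2\ra=o(\delta).
\end{equation}

\emph{Step 5: amplification.} On $[0,t^+]$, the accelerations of $\bar x_-$ and $\bar x_0$ are constant, and
\[\ddot{\bar x}_+=-M_--M_0-M_*+2M_*\la\mathbf 1_{\{t>s_{ij}\}}\ra .\]
We integrate from \eqref{eq:pts} and subtract the common term $mt^2/2$. At time $t^+$, up to $\tO(\eps)$, the three centers then have the positions and velocities of the curves
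\[-1+t^2,\qquad -\delta t,\qquad 1-t^2-2M_*\la s_{ij}-t_*\ra(t-t_*)+M_*\la(s_{ij}-t_*)^2\ra .\]
On $[0,t^+]$ these curves solve \eqref{eq:sys} for three unit masses. By \eqref{eq:read}, their state at time $0$ is
\begin{equation}\label{eq:h}
\mathbf h=\delta\,(0,\,-\chi_*,\,0,\,\chi_*-1)+o(\delta).
\end{equation}
For $|\chi_*|\le2$, Lemma~\ref{lem:amp} applies, and the three-sheet solution has signal $(1-\chi_*)^2+o(1)$. Moreover, all positions and velocities are $\tO(1)$ up to time $2T$, so leaving $G_*$ out of the virial changes the signal of the actual system by $\tO(\lambda)$. Fix $T$ so large that these two errors add up to at most $1/200$.

Suppose that (ii) fails for a sequence of systems with $\eps\to0$. Pass to a subsequence along which $\chi_*$ and the state \eqref{eq:h} converge. On $[0,t^+]$ the internal energies of $G_-,G_0,G_+$ tend to zero, by isolation and Step~2. So do their mean square spreads in position and velocity. On $[t^+,2T]$ their union is isolated by Step~1. Lemma~\ref{lem:thin} now shows that its virial at time $2T$ converges to that of the limiting three-sheet solution. Thus $\limsup|\chi-(1-\chi_*)^2|\le1/200$, a contradiction.
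\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $T$ so large that Proposition~\ref{prop:gate} holds and
\begin{equation}\label{eq:T}
\lambda^{2-p}\tau^{3-3p}<1\ \text{ in case (a)},\qquad \lambda\tau^{2-2q}<1\ \text{ in case (b)}.
\end{equation}
Constants may now depend on $T$. We then choose $\eta$ small, next $\gamma$ and $\nu$, and finally $n_0$ large. Put $t_n=2T\tau^n$. Let $S_n$ be the group of sampled sheets that start in levels $n$ and deeper, and let $N_{n,a}$ be the number that start in $\Sigma^nB_a$.

\emph{Step 1: two events of positive probability.} For $k>n_0$, let $\Omega_k$ be the event that
\begin{equation}\label{eq:counts}
\Big|\frac{N_{n,a}}{N\lambda^n}-\pi_a\Big|\le\eta\quad(n_0\le n<k,\ a\in\{-,0,+,\circ\}),\qquad \Big|\frac{\#S_k}{N\lambda^k}-(3+m)\Big|\le\eta,
\end{equation}
and that all sheets of $S_k$ start in $\Sigma^kB_\circ$. Let $k_N$ be the largest $k$ with $N\lambda^k\ge16/\eta^2$, and take $k\in\{k_N-1,k_N\}$. By Chebyshev's inequality, \eqref{eq:counts} fails with probability at most $\sum_{n\le k}4/(\eta^2N\lambda^n)\le1/2$. When it holds, $\#S_k\le4N\lambda^k\le64/(\eta\lambda)^2$. Given the counts in \eqref{eq:counts}, the sheets of $S_k$ fall in $\Sigma^kB_\circ$ independently, each with probability $\eta/(3+m)$. Hence, for large $N$,
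\begin{equation}\label{eq:c}
P(\Omega_k)\ge c:=\tfrac12(\eta/4)^{64/(\eta\lambda)^2},\qquad k=k_N-1,\,k_N .
\end{equation}

\emph{Step 2: the assumptions hold at every level.} Work on $\Omega_k$. Express $S_n$ in its own units, by applying $\Sigma^{-n}$ to the initial states, dividing masses by $\lambda^n$ and dividing time by $\tau^n$. Let $M^{(n)}$ be its mass and $Q^{(n)}=\sum m_iz_i(0)$ its first moment in these units. Then $M^{(k)}=3+m+O(\eta)$ and $Q^{(k)}=O(\eta)$. For $n<k$, with $L$ the linear part of $\Sigma$,
\begin{align*}
M^{(n)}&=3+\lambda M^{(n+1)}+O(\eta),\\
Q^{(n)}&=z_-+z_0+z_++\lambda M^{(n+1)}z_*+\lambda LQ^{(n+1)}+O(\eta).
\end{align*}
Both recursions are contracting. By $m=\lambda(3+m)$ and \eqref{eq:center}, we get $M^{(n)}=3+m+O(\eta)$ and $Q^{(n)}=O(\eta)$, uniformly in $n$ and $k$. Partition $S_n$ into the sheets that start in $B_-$, in $B_0\cup B_\circ$ and in $B_+$, and the group $G_*=S_{n+1}$. If $\eta$ is small enough, then \ref{a1}--\ref{a3} hold for all $n_0\le n<k$, with the $\eps$ of Proposition~\ref{prop:gate}.

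\emph{Step 3: the chain of negations.} The support of $\nu$ has positive distance from the line $x=x_\infty$, and velocities and accelerations are bounded. So for large $n_0$, the group $S_{n_0}$ is isolated on $[0,t_{n_0}]$. By Proposition~\ref{prop:gate}(i) and induction, $S_n$ is isolated on $[0,t_n]$ for all $n_0\le n\le k$. In its own units and frame, it is therefore a system on $[0,2T]$, with signal
\[\chi_n=8\sqrt3\,T^2(\lambda\tau)^{-3n}J_{S_n}(t_n).\]
In its own units, $S_k$ starts in a disc of radius $\eta$ and has constant internal energy $O(\eta)$. Hence $\|\dot\xi\|$ and $\|\xi\|$ remain $O(\sqrt\eta)$, and $|\chi_k|\le1/10$ for small $\eta$. By Proposition~\ref{prop:gate}(ii),
\[|\chi_{n+1}|\le\tfrac1{10}\ \Longrightarrow\ |\chi_n-1|\le\tfrac14,\qquad |\chi_{n+1}-1|\le\tfrac14\ \Longrightarrow\ |\chi_n|\le\tfrac1{10}.\]
Thus, on $\Omega_k$,
\begin{equation}\label{eq:parity}
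|\chi_n|\le\tfrac1{10}\ \text{ if $k-n$ is even},\qquad |\chi_n-1|\le\tfrac14\ \text{ if $k-n$ is odd}.
\end{equation}

\emph{Step 4: the signal is a function of the empirical measure.} Fix $n>n_0$, and consider configurations in $\Omega_{k_N-1}\cup\Omega_{k_N}$ with $\mu^N_0\to\mu_0$. The mass of $S_n$ tends to $(3+m)\lambda^n$. Its center starts from a convergent state and has a convergent constant acceleration. So its center of mass at time $t_n$ tends to a number $b_n$ that depends only on $\mu_0$.

Put $\Delta_n=(\lambda\tau^2)^{n-1}\Delta$. Let $\varphi_n$ be continuous, equal to $1$ within $\Delta_n/3$ of $b_n$, and equal to $0$ beyond distance $2\Delta_n/3$. We apply Proposition~\ref{prop:gate}(i) to the isolated group $S_{n-1}$. It shows that for large $N$, at time $t_n$, we have $\varphi_n=1$ on $S_n$ and $\varphi_n=0$ on all other sheets. Define
\[\psi_n(z,z')=\frac{8\sqrt3\,T^2(\lambda\tau)^{-3n}}{2(3+m)\lambda^n}\,\varphi_n(x)\varphi_n(x')(x-x')(v-v'),\]
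cut off outside the bounded range of possible velocities. By \eqref{eq:J}, $\Phi^N_n-\chi_n\to0$ along every such sequence of configurations. Since $\mu_0^N\to\mu_0$ in probability, and $k_N-1$ and $k_N$ have different parities, \eqref{eq:main} follows from \eqref{eq:c} and \eqref{eq:parity}.

\emph{Step 5: regularity of the data.} In case (a), level $n$ contributes $C(\lambda^{2-p}\tau^{3-3p})^n$ to $\int f_0^p$. By \eqref{eq:T}, $f_0$ tends to the density of $\nu$ in $L^1\cap L^p$ as $n_0\to\infty$. Smooth, compactly supported probability densities that vanish near the line $x=x_\infty$ are dense among the probability densities in $L^p$, which proves (a).

In case (b), the projection of $\Sigma^n\cB$ on the $x$-axis has length $4(\lambda\tau^2)^n$. On the part of it outside the projection of $\Sigma^{n+1}\cB$, we have $\rho_0\le C\tau^{-2n}$ and $|v_0'|\le C\tau^{-n}$. So $\rho_0$ and $v_0'$ belong to $L^q$ by \eqref{eq:T}.
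\end{proof}

For the corollary we use the following theorem of \citet{amb}. Let a vector field be divergence free, belong to $L^1_{\rm loc}([0,\infty);BV_{\rm loc})$ and grow at most linearly. Then it has a flow $Z_t$ such that $t\mapsto Z_t(z)$ is an integral curve starting at $z$ for almost every $z$, and each $Z_t$ is invertible up to null sets and preserves Lebesgue measure. The comparison of trajectories below is in the spirit of \citet{cc}.

\begin{lem}\label{lem:limit}
Consider solutions of \eqref{eq:N} whose initial empirical measures have uniformly bounded supports and converge weakly to a density $f_0$. Along a subsequence, $\mu^N_t$ converges for every $t\ge0$ to a weakly continuous distributional solution $f$ of \eqref{eq:VP}. This solution conserves energy, and $f(t)=f_0\circ Z_t^{-1}$, where $Z$ is an area-preserving flow of $(v,1-2F_t(x))$.
\end{lem}

\begin{proof}
Since $|\ddot x_i|\le1$, the empirical laws of the paths converge along a subsequence to a law $\Pi$ on $C^1([0,\infty))$. Let $\rho_t$ be the law of the position at time $t$ under $\Pi$, with distribution function $F_t$. Each path $Y$ in the support of $\Pi$ is a limit of paths of sheets. The limit points of their ranks at time $t$ lie between $F_t(Y(t)-)$ and $F_t(Y(t))$. By Fatou's lemma,
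\begin{equation}\label{eq:incl}
1-2F_t(Y(t))\le\ddot Y(t)\le1-2F_t(Y(t)-)\qquad\text{for almost every }t .
\end{equation}
The field $(v,1-2F_t(x))$ satisfies the hypotheses of Ambrosio's theorem. Let $Z=(X,\dot X)$ be its flow. We claim that for almost every $z$, the path $X(\cdot,z)$ is the only solution of \eqref{eq:incl} that starts from $z$.

Fix $S,W>0$ and put
\[K_\ell(z)=\frac1\ell\int_0^S\rho_t\big([X(t,z)-\ell,X(t,z)+\ell]\big)\,dt .\]
For $t\le S$, the map $Z_t$ preserves area and sends $\{|v|\le W\}$ into $\{|v|\le W+S\}$. Hence $\int_{|v|\le W}K_\ell\,dz\le4S(W+S)$, and by Fatou's lemma $\liminf_{\ell\to0}K_\ell(z)<\infty$ for almost every $z$. Fix such a $z$. Suppose that a solution $Y$ of \eqref{eq:incl} starting from $z$ agrees with $X(\cdot,z)$ on $[0,t']$, where $t'<S$, but on no longer interval. Let $t_\ell$ be the first time at which $|Y-X|=\ell$, so that $t_\ell\downarrow t'$ as $\ell\downarrow0$. On $[t',t_\ell]$ we have $|\ddot Y-\ddot X|\le2\rho_t([X-\ell,X+\ell])$. Integrating twice gives $1\le2(t_\ell-t')K_\ell(z)$, which is impossible for all small $\ell$. This proves the claim.

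Since the initial law is absolutely continuous, $\Pi$ is the image of $f_0$ under $z\mapsto X(\cdot,z)$. So the limit of $\mu^N_t$ has the density $f_0\circ Z_t^{-1}$, which solves \eqref{eq:VP} by the chain rule along the flow. The energy $\frac12\int v^2d\mu+\frac12\iint|x-x'|\,d\mu\,d\mu$ is conserved by \eqref{eq:N}, and it passes to the limit because the supports are uniformly bounded at each time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonuniq}]
By \eqref{eq:c} and the law of large numbers, there are two sequences of initial configurations with $\mu^N_0\to f_0$, the first in $\Omega_k$ for the even $k\in\{k_N-1,k_N\}$ and the second for the odd one. Lemma~\ref{lem:limit} gives a solution from each sequence. By \eqref{eq:parity} and Step~4 of the proof of Theorem~\ref{thm:main}, for every $n>n_0$ the double integral of $\psi_n$ at time $t_n$ is at most $1/10$ for one solution and at least $3/4$ for the other.
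\end{proof}

\end{document}
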